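# The step pair correlation function is realizable at the hyperuniform density in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We address the realizability problem for the step function: at which intensities does there exist a stationary point process whose pair correlation function equals $0$ on a ball $B$ and $1$ elsewhere? Nonnegativity of the structure factor forces the intensity to be at most $1/|B|$, and realizations were known up to $1/(e|B|)$. We prove that the upper bound is attained in every sufficiently high dimension, by an isotropic, mixing and hyperuniform sphere packing. The packing is obtained by successive thinnings, each driven by a smooth linear statistic at a larger scale than the previous one. Cumulant bounds of Brillinger type show that each thinning acts on the structure factor almost as a linear filter, and a fixed point argument removes the remaining errors. We also show that the upper bound is not attained on the line.

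## 1. Introduction

The realizability problem asks which pairs $(\rho,g)$ are the intensity and the pair correlation function of a stationary point process. Two conditions are clearly necessary: $g$ and the structure factor $S$ must be nonnegative. Further conditions exist [22], and a complete list is known [12], but it is infinite and hard to check.

The basic test case is the step function
$$g(x)=\mathbf 1_{x\notin B},$$
where $B$ is a centered ball. It describes a packing of equal spheres with no pair correlation other than the exclusion rule. Here $S(0)=1-\rho|B|$, so that $\rho|B|\le1$. The value $\rho|B|=1$, which is the packing fraction $2^{-d}$, was named the *terminal density* by Torquato and Stillinger [18]. A realization at this density is hyperuniform. Whether one exists is an open question, discussed in [7, 8, 18] and in [11, Appendix A]. In high dimensions, a positive answer is the simplest instance of the conjecture of Torquato and Stillinger [19] that the two positivity conditions suffice for disordered sphere packings.

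The main contribution of this paper is a positive answer in all sufficiently high dimensions (Theorem 3.1). We complement it with a negative answer in dimension one (Theorem 3.2).

To our knowledge, the best previous range of realizability is $\rho|B|\le 1/e$. It follows from the inclusion–exclusion construction of Ambartzumian and Sukiasian [2], extended by Kuna, Lebowitz and Speer [11]. On the line it also follows from a renewal construction [7]. Simulations suggest that the terminal density is reached in dimensions two and three, and nearly reached in dimension one [8, 21]. The ghost packing of [20], a limit of Matérn's second model [16], has the terminal density, and its pair correlation function is pointwise close to the step function for large $d$. However, the difference carries a mass close to $1/2$, so this packing is not hyperuniform. Recent constructions of hyperuniform processes [4, 14] control the order of vanishing of $S$ at the origin, but they do not prescribe $g$.

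Our starting point is the approach of Mastrilli, Błaszczyszyn and Lavancier [15] to the estimation of the hyperuniformity exponent. They read the low frequencies of $S$ from smooth linear statistics at several scales. To control these statistics, they play the power of the scale gained by normalization against a crude total variation bound on the cumulants. We use such statistics to modify the low frequencies instead of measuring them. Given a packing $\Phi$ and a kernel $\varphi$, we keep a point $x$ with probability close to
$$p\,(1+F(x)),\qquad F(x)=\frac1\rho\sum_{y\in\Phi}\varphi(x-y)-\int\varphi .$$
This preserves the exclusion rule. To first order, it multiplies $S$ by $(1+\widehat\varphi)^2$ and adds a white noise of size $1-p$. When $\varphi$ is an average at scale $R$, the statistic $F$ has size $R^{-cd}$. We can therefore take $p$ very close to one while changing $S$ by a large factor at frequencies of order $1/R$. The next thinning, at a larger scale, removes most of the new white noise, and so on. All our losses are powers of $R$ with exponents much smaller than $d$, which is why the scheme converges in high dimensions.

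Section 2 fixes the notation and states the cumulant bounds. Section 3 presents the results and the construction. Section 4 contains their proofs, and the Appendix proves the cumulant bounds.

## 2. Preliminaries

### 2.1. General notations

Except in Section 4.6, $B$ is the open centered ball of volume one in $\mathbb R^d$, and $D$ is its radius. We write $b=\mathbf 1_B$, and $\delta$ for the Dirac mass at the origin. Multiplication by $\mathbf 1_{B^c}$ is denoted by $P$, and multiplication by $\mathbf 1_B$ by $Q$. We set $\|f\|_*=\max(\|f\|_1,\|f\|_\infty)$ and
$$\beta=2^{-d/6}.$$
The letter $C$ denotes absolute constants, which may change from line to line. They never depend on $d$, and neither do the constants $C_m$ or $C_{m,p}$.

Let $\mathcal A$ be the algebra of real power series $v=\sum_n v_nz^n$ with $\|v\|_{\mathcal A}=\sum_n|v_n|<\infty$. We identify $v$ with the measure $v_0\delta+\sum_{n\ge1}v_nb^{*n}$, so that products become convolutions. Since $0\le b^{*n}\le1$, we have $\|v-v_0\delta\|_*\le\|v\|_{\mathcal A}$.

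The dimension enters the construction through the next estimate.

**Lemma 2.1.** *For $n\ge2$,*
$$\sup_{B^c}b^{*n}\le\int_Bb^{*n}\le n^{-d/6}.$$

*Proof.* The first inequality holds because $b^{*n}$ is radially nonincreasing and $|B|=1$. The integral equals $b^{*(n+1)}(0)$. The sharp Young inequality [3, 6] gives
$$\|f^{*(n+1)}\|_\infty\le\Big(\frac{(1+1/n)^n}{n+1}\Big)^{d/2}\|f\|_{1+1/n}^{n+1}.$$
Take $f=b$. The fraction is at most $n^{-1/3}$: this is checked directly for $n=2,3$, and follows from $(1+1/n)^n\le e$ for $n\ge4$. ∎

### 2.2. Packings and hyperuniformity

Let $\Phi$ be a stationary point process with intensity $\rho$ and second factorial moment measure $\rho^2g(x-y)\,dx\,dy$. We set
$$h=g-1,\qquad u=\delta/\rho+h .$$
Then $\rho^2u$ is the reduced covariance measure of $\Phi$, and $S=\rho\widehat u$ is its structure factor. The process is hyperuniform if $S(0)=0$. It has hyperuniformity exponent $\alpha$ if $S(k)\sim t|k|^\alpha$ at the origin for some $t>0$.

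We call $\Phi$ a *packing* if its points are at mutual distance at least $D$. Such configurations form a compact set for the vague topology. On this set, the statistics $\Phi(f)=\sum_{x\in\Phi}f(x)$ are bounded and continuous when $f$ is continuous with compact support. Hence moment measures pass to weak limits of packings.

We denote by $c_m$ the $m$-th cumulant measure of the random measure $\Phi$, diagonals included, and we set
$$\|c_m\|=|c_m|\big([0,1]^d\times(\mathbb R^d)^{m-1}\big).$$
Finiteness of all these norms is Brillinger mixing.

### 2.3. Local rules on a Poisson graph

Our packings are subsets of a Poisson process $\Pi$ of intensity $\lambda=2\log d$. Each point of $\Pi$, and each ordered pair of distinct points, carries its own sequence of independent uniform variables.

A *level* is a radial integrable kernel $\kappa:\mathbb R^d\to[0,1]$ together with one of the pair variables. Different levels use different variables. There is an arrow $x\to y$ at this level if the variable of $(x,y)$ is smaller than $\kappa(x-y)$. Two points are $\kappa$-neighbors if an arrow joins them in either direction. In particular, $x$ and $y$ are $b$-neighbors when $x-y\in B$.

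**Definition 2.2.** A *word* is a finite sequence of levels $w=(\kappa_1,\dots,\kappa_n)$ ending with $b$. Its weight is
$$|w|=\prod_i\big(2+\lambda\|\kappa_i\|_1\big).$$
The set $V_w(x)$ is obtained from $\{x\}$ by adding all its $\kappa_1$-neighbors, then all $\kappa_2$-neighbors of the resulting set, and so on. A score $\zeta(x)$ is *$w$-local* if it is an isometry invariant function of $x$ and of the points of $V_w(x)$, with their variables. A subset of $\Pi$ is $w$-local if its indicator is.

We write $\mathbb E^0$ and $\mathbb E^{0,x}$ for expectations when the point $0$, or the points $0$ and $x$, are added to $\Pi$. The following bounds are proved in the Appendix.

**Proposition 2.3.** *Let $\Phi$ be a $w$-local subset of $\Pi$.*

1. *For $m\ge2$, we have $\|c_m\|\le|w|^{C_m}$. Off the diagonal, the image of $|c_m|$ under the projection on the first two coordinates has a density $\pi_m(x_2-x_1)$, and $\|\pi_m\|_*\le|w|^{C_m}$.*
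2. *If $w=(b,b)$, then $\pi_2\le\beta|w|^C$ and $\pi_3\le\beta^{1/2}|w|^C$ on $B^c$.*
3. *Let $\zeta_1,\zeta_2$ be $w$-local scores with $|\zeta_i(x)|\le A\,\#V_w(x)$. Put*
$$\tau_1^2=\mathbb E^0\zeta_1(0)^2,\qquad \tau_2^2=\tau_1^2+\sup_x\mathbb E^{0,x}\zeta_1(0)^2 .$$
*The off-diagonal covariance density of $\sum_x\zeta_1(x)\delta_x$ and $\sum_x\zeta_2(x)\delta_x$ has $L^1$ norm at most $\tau_1A|w|^C$ and $L^\infty$ norm at most $\tau_2A|w|^C$.*
4. *Add one or two points to $\Pi$, one of them at $0$. Let $Z$ be the number of points that enter or leave $\Phi$. Then $Z$ and $\#V_w(0)$ have $L^{16}$ norms at most $|w|^C$.*

## 3. Realizing the step function

### 3.1. Main results

**Theorem 3.1.** *There exists $d_0$ such that, for every $d\ge d_0$, there is a stationary, isotropic and mixing point process in $\mathbb R^d$ with intensity $1/|B|$ and pair correlation function $\mathbf 1_{B^c}$. Consequently, for $d\ge d_0$, the step function is realizable at intensity $\rho$ if and only if $\rho|B|\le1$.*

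The structure factor of this process is
$$S(k)=1-\widehat b(k)\sim \frac{D^2|k|^2}{2(d+2)}\qquad(k\to0),$$
so it is hyperuniform with exponent $2$.

**Theorem 3.2.** *In dimension one, there exists $\varepsilon>0$ such that the step function is not realizable when $\rho|B|>1-\varepsilon$.*

**Remark 3.3.** We do not compute $d_0$, and the dimensions $2\le d<d_0$ remain open. We make no claim about the conjecture of [19] for other pair correlation functions, and we obtain no new bound on the density of sphere packings.

The rest of this section describes the construction behind Theorem 3.1. From now on, $d$ is large.

### 3.2. Thinning by a linear statistic

Let $\Phi$ be a $w$-local packing with intensity $\rho\in[1,2]$. Let $\varphi$ be a radial function vanishing on $B$, with
$$\|\varphi\|_\infty\le\theta\le\tfrac12,\qquad \|\varphi\|_1\le H,\qquad H\ge1 .$$
Choose $\eta\in(0,\frac12]$ and a new intensity $\rho'>0$, and set $M=200H\eta^{-2}\log(1/\theta)$. We assume that
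$$M\theta\le1,\qquad \rho'(1+\eta)\le\rho(1-\eta). \tag{1}$$

The statistic $F$ of the Introduction depends on too many points for Proposition 2.3 to be useful. As in the theory of Bernoulli factories [17], we replace it by a sampled version. Introduce a new level $\kappa=M|\varphi|$ and put
$$\widetilde F(x)=\frac1{\rho M}\sum_{y\in\Phi:\ x\to y}\operatorname{sgn}\varphi(x-y)-\int\varphi ,\qquad f(x)=\max\big(-\eta,\min(\eta,\widetilde F(x))\big).$$

**Definition 3.4.** The *$\varphi$-thinning* $\Phi'$ of $\Phi$ keeps each $x\in\Phi$ with probability $p(1+f(x))$, using a fresh variable attached to $x$. The constant $p$ is chosen so that $\Phi'$ has intensity $\rho'$.

We have $p\le\rho'/(\rho(1-\eta))$, so (1) ensures that these probabilities are at most one. The process $\Phi'$ is a $(\kappa,w)$-local packing. Its total correlation function $h'$ is nearly that of a linear filter applied to $\Phi$.

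**Proposition 3.5.** *Let $T\ge\max(|w|,M)$ and $\gamma=\sup_{B^c}(\pi_2+\pi_3)$, where $\pi_2,\pi_3$ refer to $\Phi$. Then, on $B^c$,*
$$h'=(\delta+\varphi)*(\delta+\varphi)*u+E,$$
*with*
$$\|E\|_1\le\theta\,T^C,\qquad \|E\|_\infty\le\theta(\theta+\gamma)\,T^C .$$

### 3.3. The initial packing

Since thinning removes points, we need a packing slightly denser than the terminal density. Give each point of $\Pi$ a uniform time in $[0,\lambda]$, and let $B'$ be the centered ball of volume $1-1/d$.

Let $\Psi'$ be Matérn's process: it consists of the points $x\in\Pi$ such that no earlier point of $\Pi$ lies in $x+B'$. Let $\Psi$ consist of the points $x\in\Psi'$ such that no earlier point of $\Psi'$ lies in $x+B$. Then $\Psi$ is a $(b,b)$-local packing.

**Proposition 3.6.** *The intensity of $\Psi$ satisfies $1+\frac1{3d}\le\rho_\Psi\le1+\frac2d$. Moreover,*
$$h_\Psi=-b+\tfrac12P(b*b)+e_\Psi,$$
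*where $e_\Psi$ vanishes on $B$, $\|e_\Psi\|_1\le d^{-1/3}$ and $\|e_\Psi\|_\infty\le\beta d^C$.*

### 3.4. The multi-scale scheme

For $j\ge0$, set
$$N_j=2^{2^j},\qquad T_j=d^{2^j},\qquad \beta_j=N_j^{-d/6}=\beta^{2^j},\qquad \rho_j=1+T_j^{-2},\qquad r_j=\frac{z^{N_j}}{N_j}.$$
We use two facts repeatedly. First, $\prod_{i\le j}T_i\le T_j^2$. Second, for each fixed $C$, the numbers $\beta_jT_j^C=(\beta d^C)^{2^j}$ are summable, with sum at most $2\beta d^C$ when $d$ is large.

The $j$-th packing is meant to have intensity $\rho_j$ and total correlation function close to $-b+Pr_j$. The excess $r_j$ has mass $1/N_j$ and is spread over the scale $\sqrt{N_j}\,D$. To pass from $r_j$ to $r_{j+1}$, define
$$W_j=\frac1{\rho_j}-z+r_j,\qquad W_j^+=\frac1{\rho_j}-z+r_{j+1},\qquad a_j=\Big(\frac{W_j^+}{W_j}\Big)^{1/2}.$$
Define also $W=1/\rho_\Psi-z+r_0$. On functions supported in $B^c$, we consider the operators
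$$K\psi=2P(W*\psi),\qquad K_j\psi=P(a_j^2*\psi).$$

**Lemma 3.7.** *The series $a_j$ belongs to $\mathcal A$, has norm at most $T_j^C$, and $a_j-1$ is divisible by $z^{N_j}$. The operators $K$ and $K_j$ have right inverses $R$ and $R_j$. On both $L^1(B^c)$ and $L^\infty(B^c)$,*
$$\|R\|\le C,\qquad \|R_j\|\le T_j^C .$$
*All four operators preserve radial functions and are weak\* continuous on $L^\infty(B^c)$.*

The scheme has one free parameter, a kernel $\psi$ in the convex set
$$\mathcal K=\big\{\psi\text{ radial}:\ \psi=0\text{ on }B,\ \ \|\psi\|_1\le d^{-1/4},\ \ \|\psi\|_\infty\le\beta^{1/2}\big\}.$$
Its role is to cancel in advance the errors made at all later scales.

- Let $\Phi_0$ be the $\psi$-thinning of $\Psi$ to intensity $\rho_0$, with $H=1$, $\theta=\beta^{1/2}$ and $\eta=1/(10d)$.
- Let $\Phi_{j+1}$ be the $\varphi_j$-thinning of $\Phi_j$ to intensity $\rho_{j+1}$, where $\varphi_j=P(a_j-\delta)$. Here $H=\|a_j\|_{\mathcal A}$, $\theta=\beta_jH$ and $\eta=T_j^{-2}/10$.

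We write the total correlation function of $\Phi_j$ as
$$h_j=-b+Pr_j+e_j .$$
The function $e_j$ is radial and vanishes on $B$.

**Proposition 3.8.** *For every $\psi\in\mathcal K$, the scheme is well defined, and $\Phi_j$ is local for a word of weight at most $T_j^C$. Moreover,*
$$e_0=K\psi+E_{\rm in},\qquad e_{j+1}=K_je_j+E_j,$$
*where*
$$\|E_{\rm in}\|_1\le Cd^{-1/3},\qquad \|E_{\rm in}\|_\infty\le Cd^{-1/4}\beta^{1/2},\qquad \|E_j\|_*\le\beta_jT_j^C .$$

## 4. Proofs of the results of Section 3

### 4.1. Effect of one thinning

*Proof of Proposition 3.5.* Note that $\lambda$, $H$ and $1/\eta$ are at most $T$, and that the word $(\kappa,w)$ has weight at most $T^C$. Put $\xi=\Phi/\rho-1$ and $F=\varphi*\xi$.

*Step 1: the truncation is rarely active.* Let $\chi$ be $\varphi$ or $|\varphi|$. The variable $\xi(\chi)$ is centered. By Proposition 2.3(1), its cumulant of order $m\ge2$ is at most $\theta^{m-1}H\|c_m\|$ in absolute value. Summing over the partitions of $16$ elements without singletons gives
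$$\mathbb E\,\xi(\chi)^{16}\le\theta^8T^C .$$
Adding one or two points changes $\xi(\chi)$ by at most $\theta Z$. By Proposition 2.3(4), the same bound therefore holds under $\mathbb E^0$ and $\mathbb E^{0,x}$. Under either law, outside an event of probability $\theta^8T^C$,
$$|F(0)|\le\eta/2,\qquad \rho^{-1}\Phi(|\varphi|)\le2H .$$

Given $\Phi$, the difference $\widetilde F(0)-F(0)$ is a sum of independent centered variables bounded by $1/M$. Its variance is at most $\rho^{-1}\Phi(|\varphi|)/M$. When the two bounds above hold, Bernstein's inequality shows that it exceeds $\eta/2$ in absolute value with probability at most
$$2\exp\big(-M\eta^2/(20H)\big)=2\theta^{10}.$$
Hence $|\widetilde F(0)|>\eta$ with probability at most $\theta^8T^C$.

Let $G=\mathbf 1_\Phi\,(f-\widetilde F)$. We have $|G|\le|\widetilde F|\,\mathbf 1_{|\widetilde F|>\eta}$ and $|\widetilde F|\le H+\#V_{(\kappa,w)}$. By Hölder's inequality,
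$$\mathbb E^0G(0)^2+\sup_x\mathbb E^{0,x}G(0)^2\le\theta^4T^C . \tag{2}$$

*Step 2: the untruncated statistic.* Given $\Phi$, the variables $\widetilde F(x)$, $x\in\Phi$, are independent with means $F(x)$. Thus the measure $\rho^{-1}\sum_{x\in\Phi}(1+\widetilde F(x))\delta_x$ has the same intensity and the same off-diagonal covariance as
$$(1+\xi)(1+F)=1+(\xi+F)+\xi F .$$
Since $\varphi$ vanishes near $0$, this intensity is $1+\int\varphi h$, which is within $\theta T^C$ of $1$.

We expand the covariance density at $x\ne0$ in cumulants, using subscripts for the points of evaluation. It equals
$$\begin{aligned}&\big((\delta+\varphi)*(\delta+\varphi)*u\big)(x)\\&+\operatorname{cum}(\xi_0,F_0,\xi_x+F_x)+\operatorname{cum}(\xi_x,F_x,\xi_0+F_0)\\&+\operatorname{cum}(\xi_0,F_0,\xi_x,F_x)+h(x)\,(\varphi*\varphi*u)(x)+(\varphi*u)(x)^2 .\end{aligned}$$
This is an identity between densities of measures, and all integrals converge absolutely by Proposition 2.3(1). That proposition also gives the following bounds.

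- We have $|\operatorname{cum}(\xi_0,F_0,\xi_x)|\le\theta\pi_3(x)$.
- The function $\operatorname{cum}(\xi_0,F_0,F_x)$ is bounded by $\theta^2\|c_3\|$, and its $L^1$ norm is at most $\theta H\|c_3\|$.
- We have $|\operatorname{cum}(\xi_0,F_0,\xi_x,F_x)|\le\theta^2\pi_4(x)$.
- We have $|h|\le\pi_2$ and $\|\varphi*\varphi*u\|_\infty\le\theta T^C$.
- We have $\|\varphi*u\|_\infty\le\theta T^C$ and $\|\varphi*u\|_1\le T^C$.

The first two bounds also hold with the roles of $0$ and $x$ exchanged. So on $B^c$, all terms but the first satisfy the bounds claimed for $E$.

*Step 3: conclusion.* Let $Y=\rho^{-1}\sum_{x\in\Phi}(1+f(x))\delta_x$, and let $\mu\in[\frac12,\frac32]$ be its intensity. Then $h'$ is the off-diagonal covariance density of $Y$ divided by $\mu^2$.

By (2) and Proposition 2.3(3), replacing $\widetilde F$ by $f$ changes the covariance density by at most $\theta^2T^C$ in the norm $\|\cdot\|_*$. It changes the intensity by at most $\theta^2T^C$. Therefore $|\mu^{-2}-1|\le\theta T^C$.

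Finally, on $B^c$, the main term of Step 2 is bounded by $\gamma+\theta T^C$ and has $L^1$ norm at most $T^C$. Dividing it by $\mu^2$ thus produces an error of the claimed size. ∎

### 4.2. The initial packing

*Proof of Proposition 3.6.* Put $v=1-1/d$ and $q=\mathbf 1_{B'}*\mathbf 1_{B'}$. The intensity of $\Psi'$ is
$$\rho_{\Psi'}=\frac{1-e^{-\lambda v}}v=1+\frac1d+O(d^{-2}).$$
For $x\notin B'$, two points at separation $x$, with times $t<t'$, both survive with probability $e^{-v(t+t')+tq(x)}$. Lemma 2.1 and scaling give $q(x)\le\beta$. Therefore
$$\rho_{\Psi'}^2\,h_{\Psi'}(x)=2\iint_{0<t<t'<\lambda}e^{-v(t+t')}\big(e^{tq(x)}-1\big)\,dt\,dt'=\Big(\frac12+O(d^{-1})\Big)q(x). \tag{3}$$

Each point of $\Delta=\Psi'\setminus\Psi$ is the later point of a pair of $\Psi'$ whose difference lies in $B\setminus B'$. By (3), the intensity of $\Delta$ is at most $\frac1{2d}+O(d^{-2})$. This gives the bounds on $\rho_\Psi$.

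Apply Proposition 2.3(3) with $\zeta_1=\mathbf 1_\Delta$, for which $\tau_1\le d^{-1/2}$, and with $|w|=(2+\lambda)^2$. It shows that the off-diagonal covariance densities of $\Psi$ and $\Psi'$ differ in $L^1$ by at most $d^{-1/2}(\log d)^C$. Since $\|b*b-q\|_1=1-v^2\le2/d$, the bound on $\|e_\Psi\|_1$ follows from (3).

The bound on $\|e_\Psi\|_\infty$ follows from Proposition 2.3(2) and Lemma 2.1. ∎

### 4.3. The filters and their inverses

*Proof of Lemma 3.7.* We first show that, for $N\ge2$ and complex $|z|\le1$,
$$|1-z+z^N/N|\ge0.04/N. \tag{4}$$
This is clear if $|1-z|\ge1.2/N$. Otherwise,
$$|\arg z^N|\le N\arcsin(1.2/N)\le2\arcsin0.6,\qquad |z|^N\ge(1-1.2/N)^N\ge0.16 .$$
As $\cos(2\arcsin0.6)=0.28$, we get $\operatorname{Re}z^N\ge0.04$. Together with $\operatorname{Re}(1-z)\ge0$, this proves (4).

Each of $W$, $W_j$ and $W_j^+$ has the form $U=1/\rho-z+z^N/N$ with $|1/\rho-1|\le0.02/N$. So $|U|\ge0.02/N$ and $|U'|\le2$ on the closed unit disc. For a function $\phi$ holomorphic near this disc, the Cauchy–Schwarz inequality and Parseval's identity give
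$$\|\phi\|_{\mathcal A}\le|\phi(0)|+2\sup_{|z|\le1}|\phi'(z)| .$$
Hence $\|U^t\|_{\mathcal A}\le CN^2$ for $|t|\le1$. It follows that $\|W^{\pm1}\|_{\mathcal A}\le C$, and that $a_j^{\pm1}$ and $a_j^{\pm2}$ have norms at most $T_j^C$. Since $W_j^+-W_j$ is divisible by $z^{N_j}$, so are $a_j^{\pm1}-1$ and $a_j^{\pm2}-1$.

Now let $v$ be invertible in $\mathcal A$, with $v-v_0$ divisible by $z^N$ for some $N\ge1$. Viewing $v$ as a convolution operator, we have
$$(PvP)(Pv^{-1}P)=P-(PvQ)(Qv^{-1}P).$$
Put $\sigma=\max(N,2)^{-d/6}$. By Lemma 2.1, the norm of $PvQ$ on $L^\infty$ is at most
$$\sup_{B^c}\sum_{n\ge N}|v_n|\,b^{*(n+1)}\le\sigma\|v\|_{\mathcal A}.$$
By duality, the norm of $Qv^{-1}P$ on $L^1$ is at most $\sigma\|v^{-1}\|_{\mathcal A}$. So $(PvQ)(Qv^{-1}P)$ has norm at most $\sigma\|v\|_{\mathcal A}\|v^{-1}\|_{\mathcal A}$ on both spaces.

For $v=2W$ and for $v=a_j^2$, this quantity is at most $1/2$. A Neumann series then gives a right inverse of $PvP$ with norm at most $2\|v^{-1}\|_{\mathcal A}$. All these operators commute with rotations. On $L^\infty(B^c)$ they are adjoints of bounded operators on $L^1(B^c)$, which gives weak\* continuity. ∎

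### 4.4. Errors along the scheme

*Proof of Proposition 3.8.* Lemmas 2.1 and 3.7 give
$$\|\varphi_j\|_\infty\le\beta_j\|a_j\|_{\mathcal A},\qquad \|\varphi_j\|_1\le\|a_j\|_{\mathcal A}.$$
The number $M$ is at most $d^C$ for the first thinning and at most $T_j^C$ for the $\varphi_j$-thinning. It does not depend on the word of the packing being thinned. Conditions (1) hold by the choice of the parameters, so the scheme is well defined. The weight of the word of $\Phi_j$ is at most $d^C\prod_{i<j}T_i^C$, hence at most $T_j^C$ with a larger absolute constant.

*The first thinning.* We have $u_\Psi=W-Qr_0+e_\Psi$, and this measure has total variation at most $C$. Proposition 3.5 gives $e_0=K\psi+E_{\rm in}$ with
$$E_{\rm in}=e_\Psi+2P\big(\psi*(e_\Psi-Qr_0)\big)+P(\psi*\psi*u_\Psi)+E .$$
Here $\theta=\beta^{1/2}$, and $\gamma\le\beta^{1/2}d^C$ by Proposition 2.3(2). Thus
$$\|E\|_1\le\beta^{1/2}d^C,\qquad \|E\|_\infty\le\beta d^C .$$
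The bounds on $E_{\rm in}$ now follow from Proposition 3.6, the definition of $\mathcal K$, and $\|Qr_0\|_1\le\beta$.

*The later thinnings.* Put $u_j=\delta/\rho_j+h_j$ and $q_j=Q(a_j-\delta)$. Then
$$u_j=W_j-Qr_j+e_j,\qquad \delta+\varphi_j=a_j-q_j,\qquad a_j^2W_j=W_j^+ .$$
On $B^c$ we have $W_j^+=r_{j+1}$. Proposition 3.5 therefore gives $e_{j+1}=K_je_j+E_j$ with
$$E_j=E-P(a_j^2*Qr_j)-P\big(q_j*(2a_j-q_j)*u_j\big).$$
Using $\gamma\le T_j^C$, we get $\|E\|_*\le\beta_jT_j^C$.

Each of the two other terms has the form $P(q*(c\delta+v))$. Here $q$ is supported in $B$, with $\|q\|_1\le\beta_jT_j^C$ by Lemma 2.1, and $v$ is a function with $\|v\|_*\le T_j^C$. As $Pq=0$, such a term has norm at most $\|q\|_1\|v\|_*\le\beta_jT_j^C$. ∎

### 4.5. Exact cancellation and passage to the limit

*Proof of Theorem 3.1.* The errors in Proposition 3.8 depend on $\psi$. Define
$$\Gamma(\psi)=-R\Big(E_{\rm in}+\sum_{i\ge0}R_0\cdots R_iE_i\Big).$$
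The $i$-th term of the series has norm $\|\cdot\|_*$ at most $\beta_iT_i^C$. Hence
$$\|\Gamma(\psi)\|_1\le Cd^{-1/3}+\beta d^C,\qquad \|\Gamma(\psi)\|_\infty\le Cd^{-1/4}\beta^{1/2}+\beta d^C .$$
So $\Gamma$ maps $\mathcal K$ into itself when $d$ is large. We fix such a $d$. The identities $KR=I$ and $K_jR_j=I$ give, by induction on $j$,
$$e_j=K_{j-1}\cdots K_0K\big(\psi-\Gamma(\psi)\big)-\sum_{i\ge j}R_j\cdots R_iE_i . \tag{5}$$

*Step 1: approximate fixed points.* Let $A_n$ be the operator that averages a function over each shell
$$\{D+i/n\le|x|<D+(i+1)/n\},\qquad 0\le i<n^2,$$
and sets it to zero elsewhere. It contracts $L^1$ and $L^\infty$. Thus $A_n\Gamma$ maps the finite-dimensional compact convex set $\mathcal K_n=\mathcal K\cap\operatorname{range}(A_n)$ into itself.

This map is continuous. Indeed, let $\psi_k\to\psi$ in $\mathcal K_n$. Run all the schemes on the same Poisson graph, possibly with one or two added points. Each decision involves finitely many points, and almost surely no uniform variable equals its limiting threshold. By induction on $j$, the constants $p$ converge and the indicator of each point in $\Phi_j$ converges almost surely. The formula
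$$\rho_j^2\,(1+h_j(x))=\lambda^2\,\mathbb E^{0,x}\mathbf 1_{\{0,x\}\subset\Phi_j}$$
then shows that $e_j$ converges pointwise and boundedly. So $E_{\rm in}=e_0-K\psi$ and $E_j=e_{j+1}-K_je_j$ converge weak\*. The series defining $\Gamma$ converges uniformly on $\mathcal K$, and continuity follows from Lemma 3.7.

By Brouwer's theorem, there is $\psi_n\in\mathcal K_n$ with $\psi_n=A_n\Gamma(\psi_n)$. The operator $A_n$ is symmetric, and $A_nf\to f$ in $L^1$ for every radial $f\in L^1(B^c)$. The functions $\Gamma(\psi_n)$ are radial and uniformly bounded. Therefore
$$\psi_n-\Gamma(\psi_n)=(A_n-I)\Gamma(\psi_n)\longrightarrow0\quad\text{weak*.} \tag{6}$$

*Step 2: the limit process.* By compactness, along a subsequence, the sequences of packings built from $\psi_n$ converge jointly in law. The limit is a decreasing sequence of packings, which we still denote by $(\Phi_j)_{j\ge0}$. Its law is invariant under isometries, and $\Phi_j$ has intensity $\rho_j$.

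By (5), (6) and Lemma 2.1, the limit $\Phi_j$ has a pair correlation function $g_j$ with
$$\|g_j-\mathbf 1_{B^c}\|_\infty\le\beta_j+\sum_{i\ge j}\beta_iT_i^C .$$
The right-hand side tends to $0$ as $j\to\infty$. Let $\Phi=\bigcap_j\Phi_j$. Its moment measures are the decreasing limits of those of $\Phi_j$. So $\Phi$ has intensity $1$ and pair correlation function $\mathbf 1_{B^c}$.

*Step 3: mixing.* For fixed $j$ and $m$, Propositions 2.3(1) and 3.8 bound $\|c_m\|$ uniformly in $n$. These bounds pass to the limit, so each $\Phi_j$ is Brillinger mixing.

Take continuous functions $f_1,\dots,f_m$ with compact support, and translate some but not all of them to infinity by a common vector. The joint cumulant of the variables $\Phi_j(f_i)$ then tends to zero. Hence polynomials in linear statistics of $\Phi_j$ decorrelate under translation. The same holds for $\Phi$, because these statistics are bounded and
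$$\mathbb E|\Phi_j(f)-\Phi(f)|\le(\rho_j-1)\|f\|_1 .$$
Such polynomials are dense in the space of square integrable functions of $\Phi$. Thus $\Phi$ is mixing.

Independent thinning of $\Phi$ realizes the step function at every smaller intensity. Larger intensities are excluded by $S(0)\ge0$. ∎

### 4.6. The obstruction on the line

The proof exploits the fact that bounded number variance forces a periodic structure on the line, a phenomenon studied in [1], together with the equality case of Yamada's inequality [22].

*Proof of Theorem 3.2.* We now take $B=(-1,1)$, so that the terminal intensity is $1/2$. By compactness of the set of packings, it suffices to exclude this value. Suppose that $\Phi$ realizes it.

For an interval $I$ of length $n\ge1$,
$$\mathbb E\,\Phi(I)=\frac n2,\qquad \operatorname{Var}\Phi(I)=\frac n2-\frac{2n-1}4=\frac14 .$$
If $n$ is an odd integer, then $|\Phi(I)-n/2|\ge1/2$, so equality holds almost surely. By right continuity in $x$, almost surely every interval $(x,x+n]$ with $n$ odd contains either $(n-1)/2$ or $(n+1)/2$ points.

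Under the Palm distribution, label the points increasingly as $(x_j)_{j\in\mathbb Z}$, with $x_0=0$. The preceding property, used with $n=2m-1$ and $n=2m+1$, gives
$$2m-1\le x_m\le2m+1\qquad(m\ge1).$$
The laws of $x_1,x_2,\dots$ add up to the measure $\frac12\mathbf 1_{x\ge1}\,dx$. Hence $x_m$ is uniform on $[2m-1,2m+1]$.

The sequence of gaps is stationary under the Palm distribution. So, with $y_j=x_j-2j$, every difference $y_j-y_{j'}$ with $j\ne j'$ is uniform on $[-1,1]$. For $t=3\pi/2$, we obtain
$$0\le\mathbb E\Big|\sum_{j=1}^6e^{ity_j}\Big|^2=6+30\,\frac{\sin t}t=6-\frac{20}\pi<0 ,$$
a contradiction. ∎

## Appendix. Cumulants of local rules

We prove Proposition 2.3. Bounding cumulants by counting connected tuples is classical; see [10] for dependency graphs and [5] for point processes. We combine this with a formula of Good [9], which yields constants independent of the dimension.

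**Size of neighborhoods.** Consider the Poisson graph with intensity $m\lambda$ and at most two added points. Explore it from the added points along a sequence of levels. At every step, the undiscovered points form a Poisson process of intensity at most $m\lambda$. If $s$ points have been discovered, the number of new $\kappa$-neighbors is dominated by a Poisson variable of mean $2m\lambda\|\kappa\|_1s$. For an integer $p\ge1$, a Poisson variable of mean $\nu$ has $L^p$ norm at most $\nu+p$. Each step therefore multiplies the $L^p$ norm of the size by at most $1+p+2m\lambda\|\kappa\|_1$.

Let $\bar w$ be the reversed word. For any concatenation of at most $2m$ copies of $w$ and $\bar w$, we conclude that
$$\text{the size of the explored set has }L^p\text{ norm at most }|w|^{C_{m,p}}. \tag{7}$$

A point can enter or leave $\Phi$ only if its neighborhood $V_w$ contains an added point. It is then reached from that added point along $\bar w$. So (7) proves assertion (4).

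**Connected tuples.** Let $m\ge2$ and $\omega=e^{2\pi i/m}$. If $X^{(1)},\dots,X^{(m)}$ are independent copies of a random vector $X=(X_1,\dots,X_m)$, then
$$\operatorname{cum}(X_1,\dots,X_m)=\frac1m\,\mathbb E\prod_{l=1}^m\sum_{r=1}^m\omega^rX_l^{(r)} . \tag{8}$$
Indeed, the cumulants of $\sum_r\omega^rX^{(r)}$ vanish at orders $1,\dots,m-1$. At order $m$, they are $m$ times those of $X$.

We realize $m$ independent copies of $\Pi$ by giving independent uniform labels $\ell(x)\in\mathbb Z/m\mathbb Z$ to the points of a Poisson graph $\Pi^*$ of intensity $m\lambda$. For a $w$-local score $\zeta$, let $\zeta^*(x)$ be its value computed within the copy containing $x$. Let $V^*(x)$ be the $w$-neighborhood of $x$ in $\Pi^*$, which does not depend on the labels. Given the unlabeled graph, $\zeta^*(x)$ depends only on the labels in $V^*(x)$, and it is unchanged by a common shift of these labels.

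By (8), the joint cumulant measure of the random measures $\sum_x\zeta_l(x)\delta_x$, $1\le l\le m$, equals
$$\frac1m\,\mathbb E\sum_{x_1,\dots,x_m\in\Pi^*}\Big(\prod_l\omega^{\ell(x_l)}\zeta_l^*(x_l)\Big)\,\delta_{(x_1,\dots,x_m)} .$$
Suppose that the sets $V^*(x_l)$ split into two groups with disjoint unions, of sizes $k$ and $m-k$ with $0<k<m$. Shifting by one all labels in the first union preserves the conditional law of the labels. It multiplies the product by $\omega^k\ne1$. Such tuples therefore contribute zero.

In every other tuple, all the points belong to the neighborhood $\mathcal V(x_1)$ explored along $(w\bar w)^{m-1}$. The total variation of the cumulant measure is thus dominated by
$$\mathbb E\sum_{x_1\in\Pi^*}\ \sum_{x_2,\dots,x_m\in\mathcal V(x_1)}\Big(\prod_l|\zeta_l^*(x_l)|\Big)\,\delta_{(x_1,\dots,x_m)} . \tag{9}$$

**Conclusion.** Take all the scores equal to $\mathbf 1_\Phi$. Mecke's formula [13] and (9) give
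$$\|c_m\|\le m\lambda\,\mathbb E^0(\#\mathcal V(0))^{m-1},\qquad \pi_m(x)\le(m\lambda)^2\,\mathbb E^{0,x}\big[\mathbf 1_{x\in\mathcal V(0)}(\#\mathcal V(0))^{m-2}\big].$$
Since $\|\pi_m\|_1\le\|c_m\|$ and $\lambda\le|w|$, assertion (1) follows from (7).

For assertion (2), let $w=(b,b)$, $m\le3$ and $x\notin B$. If $x\in\mathcal V(0)$, then $0$ and $x$ are joined by a path of $n$ edges of level $b$, with $2\le n\le8$. By Lemma 2.1, the probability of this event is at most
$$\sum_{n=2}^8(3\lambda)^{n-1}b^{*n}(x)\le\beta|w|^C .$$
This gives the bound on $\pi_2$. The Cauchy–Schwarz inequality and (7) give the bound on $\pi_3$.

For assertion (3), take $m=2$. By (9), the covariance density is bounded by
$$(2\lambda)^2\,\mathbb E^{0,x}\big[|\zeta_1^*(0)\,\zeta_2^*(x)|\,\mathbf 1_{x\in\mathcal V(0)}\big].$$
The integral of this bound over $x$ is at most
$$2\lambda\,\mathbb E^0\Big[|\zeta_1^*(0)|\sum_{x\in\mathcal V(0)}|\zeta_2^*(x)|\Big].$$
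The copy containing $0$ is a copy of $\Pi$ to which either $0$, or both $0$ and $x$, have been added. So $\zeta_1^*(0)$ has $L^2$ norm at most $\tau_2$ in the first expression, and equal to $\tau_1$ in the second. The remaining factors are at most $A$ times the squared size of a set covered by (7). The Cauchy–Schwarz inequality completes the proof. ∎
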